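# A nonlinear Miles–Howard theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every uniformly monotone, stably stratified Gevrey shear flow on $\mathbb T\times\mathbb R$ whose Richardson number is uniformly above $1/4$ is nonlinearly asymptotically stable for the inviscid Boussinesq equations. Small perturbations of Gevrey order less than $4/3$ give global smooth solutions, which converge to a nearby shear flow at the linear rate. Unless the perturbation is itself a shear, its vorticity and density gradient together grow like $\sqrt t$ for all time, and the density overturns. For stratified Couette flow, global stability holds at every positive Richardson number.

## 1. Introduction

We consider

$$\partial_t\mathbf u+\mathbf u\cdot\nabla\mathbf u+\nabla P=\mathbf b e_2,\qquad \partial_t\mathbf b+\mathbf u\cdot\nabla\mathbf b=0,\qquad \operatorname{div}\mathbf u=0\tag{1}$$

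for $(x,y)\in\mathbb T\times\mathbb R$, where $\mathbf b$ is the buoyancy. Every pair $(U(y)e_1,B(y))$ is a steady state, with Richardson number $\mathrm{Ri}=B'/U'^2$. We write $\mathbf u=Ue_1+u$ and $\mathbf b=B+b$. The $x$-average of $f$ is $f_0$, and $f_{\neq}=f-f_0$.

### Previous results

Miles [14] and Howard [11] showed that $\mathrm{Ri}\ge1/4$ excludes growing normal modes. Linear inviscid damping is known for Couette flow (Hartman [10], Yang–Lin [15]) and near it (Bianchini–Coti Zelati–Dolce [4]). In a channel it was proved by Coti Zelati–Nualart [6] for Couette flow, and by Enciso–Nualart [7] for a class of monotone flows.

The best nonlinear result is due to Bedrossian, Bianchini, Coti Zelati and Dolce [2]. For Couette flow with $\mathrm{Ri}>1/4$ and Gevrey-$1/s$ data of size $\varepsilon$, with $s>1/2$, they prove damping **up to time $c\varepsilon^{-2}$**. At that time the vorticity and density gradient, which grow like $\varepsilon\sqrt t$, are no longer small. They expected a secondary overturning instability to carry the solution into a fully nonlinear regime. Zillinger [16] studied a simplified linearized model and left open the question of stability beyond $\varepsilon^{-2}$ for more regular data. Without buoyancy the vorticity stays bounded, and global damping is known [3, 12, 13].

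### The result

We assume

$$\inf U'>0,\qquad\inf B'>0,\qquad \|\partial_y^n(U',B')\|_{L^\infty}\le C^{n+1}n!^{1/s}\quad(n\ge0),\tag{2}$$

and one of the following:

- **(MH)** $\inf\mathrm{Ri}>1/4$;
- **(C)** $U=y$ and $B=\beta^2y$, with any $\beta>0$.

Put $\mu=\operatorname{Re}\sqrt{1/4-\inf\mathrm{Ri}}$, so that $\mu=0$ under (MH). For functions of $(z,v)\in\mathbb T\times\mathbb R$, with dual variable $\zeta=(k,\eta)$, let
$$\|f\|_{\lambda,n}=\|e^{\lambda\langle\zeta\rangle^s}\langle\zeta\rangle^n\hat f\|_{L^2}.$$

**Theorem 1.** *Let $\frac34+\frac\mu2<s<1$, $0<a<\frac12-\mu$ and $C_{\rm in}\ge1$. There are $\varepsilon_0,\lambda_*,C>0$ such that the following holds. Suppose that $\operatorname{div}u(0)=0$ and, for some $\varepsilon\le\varepsilon_0$,*
$$\|\nabla^n(u,b)(0)\|_{L^2}\le\varepsilon\,C_{\rm in}^n\,n!^{1/s}\qquad(n\ge0).$$

*(i) The solution is smooth for all $t\ge0$. There are diffeomorphisms $y\mapsto v(t,y)$ with $\|v(t)-U\|_{W^{1,\infty}}\le C\varepsilon$ such that, in the variables $(z,v)=(x-tv,v)$,*
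$$\|(u^x_{\neq},\ \langle t\rangle u^y,\ b_{\neq})\|_{\lambda_*,0}\le C\varepsilon\langle t\rangle^{-a}.$$

*(ii) There are $u_\infty(y)$ and $b_\infty(y)$ with $\|(u^x_0-u_\infty,\ b_0-b_\infty)\|_{H^n}\le C_n\varepsilon^2\langle t\rangle^{-2a}$ for every $n$.*

*(iii) Under (MH), $\|(u^x_{\neq},\langle t\rangle u^y,b_{\neq})\|_{L^2\cap L^\infty}\le C\varepsilon\langle t\rangle^{-1/2}$.*

*(iv) Under (MH), unless the data are independent of $x$,*
$$\|\operatorname{curl}u\|_{L^2}+\|\nabla b\|_{L^2}\asymp t^{1/2}\quad(t\to\infty),\qquad\liminf_{t\to\infty}\ t^{-1/2}\inf_{x,y}\partial_y\mathbf b<0.$$

The theorem removes three restrictions of [2]: the finite lifespan, the restriction to Couette flow, and, for Couette flow, the condition $\mathrm{Ri}>1/4$. By (iv), overturning does occur, with unbounded strength, but at this regularity it causes no transition. Analytic and compactly supported data are both allowed. An example far from Couette flow is $U=y+\tanh y$, $B=2y$.

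We do not prove that $3/4$ is optimal. The range $1/2<s\le3/4$ of [2] remains open for large times. The absence of walls matters: in a channel, the neutral eigenvalues found in [6] already obstruct linear damping.

### The idea

In sheared coordinates the wave transports at speed $t^{-3/2}$ and has gradients of size $t^{1/2}$. One may therefore hope that frequency $\zeta$ grows at rate at most $\min(t^{-3/2}|\zeta|,t^{1/2})$, whose time integral is of order $|\zeta|^{3/4}$. In Eulerian variables this bound is hidden by cancellations. It becomes visible in the Jacobi equation for the Lagrangian displacement, a classical object [1, 9]. This is Lemma 5.

On each interval $[T,2T]$ we build an approximate solution whose error is smaller than any power of $T$. We then show that the linearized flow around it loses only a fixed power of $T$ and a summable amount of Gevrey radius.

We use without proof the closure properties of Gevrey classes, classical asymptotics for linear ODEs, and the standard local theory: $H^\infty$ data give a unique $H^\infty$ solution, which persists while its $H^3$ norm is bounded.

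## 2. Coordinates and an operator calculus

**Constants.** Increasing $a$, we assume $a>2-2s$, and also $a>1/4$ under (MH). Parameters are chosen in this order:

1. a small radius $\lambda_0\le1$;
2. a large $M$, and then $m\gg M$;
3. $\kappa>0$ with $2\kappa\le2s+a-2$ and $4\kappa(m+1)\le as$;
4. a large $L$, and then a large $T_0$.

Throughout, $T\ge T_0$, $\lambda\in[\lambda_0/2,\lambda_0]$, and $\epsilon$ is small independently of $T$. The constants $C_\circ,c_\circ$ depend only on the steady state, $s$ and $a$. The constants $C,K$ may also depend on $\lambda_0,M,m,\kappa$, but not on $L,T,\epsilon$. The symbol $m'$ means $m$ minus an absolute constant. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and inner product of $L^2(dz\,dv)$, and identify Fourier multipliers with their symbols.

**Coordinates.** We use a form of the coordinates of [3]. Let $y^\circ=U^{-1}$ and
$$y=y^\circ(v)+Y(t,v),\qquad x=z+tv,\qquad J=\partial_vy,\qquad\alpha=1/J.$$
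Then $\partial_x=\partial_z$ and $\partial_y=\alpha(\partial_v-t\partial_z)$. The operators $\nabla$, $\nabla^\perp=(-\partial_y,\partial_x)$ and $\Delta$ are always the physical ones, while $\partial=(\partial_z,\partial_v)$. Vectors have Cartesian components. A superscript $\circ$ denotes the value at the steady state with $Y=0$.

For $k\ne0$ put
$$\sigma=\eta-kt,\qquad\ell=(k^2+\sigma^2)^{1/2},\qquad p=|k|/\ell,$$
and put $p=0$ for $k=0$. For $k\neq0$ and $0\le t\le2T$,
$$t\le2\ell\langle\zeta\rangle,\qquad\langle\zeta\rangle\le C(\ell+|k|T)\le CT\ell.\tag{3}$$

**Orders of operators.** Write $d=\zeta-\zeta'$. A weight $\mathsf w$ is *tempered* if $\mathsf w(\zeta)\le C_\circ\langle d\rangle^n\mathsf w(\zeta')$ for an absolute $n$. It is *$\eta$-tempered* if this holds when $k=k'$. The weights $\ell$ and $p$ are $\eta$-tempered.

For $j=(k,n)\in\mathbb Z^2$, let $\Box_j$ project onto the frequencies $\{k\}\times[n,n+1)$. For an operator $\mathcal B$ put $\mathcal B_{ij}=\|\Box_i\mathcal B\Box_j\|$. We write

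- $\mathcal B=O(\mathsf w)$ if $\mathcal B_{ij}\le C\,\mathsf w(i)\langle i-j\rangle^{-m'}e^{-\lambda|i-j|^s}$;
- $\mathcal B=O_\circ(\mathsf w)$ if $\mathcal B$ commutes with $\partial_z$ and $\mathcal B_{ij}\le C_\circ\mathsf w(i)e^{-c_\circ|i-j|^s}$.

Only finitely many constants $c_\circ$ occur, and we take $\lambda_0\le c_\circ/2$ for all of them. Subadditivity of $|\cdot|^s$ and Schur's test give the following rules.

**(R1)** Tempered orders multiply under composition and are preserved by adjoints. For operators commuting with $\partial_z$, $\eta$-tempered orders suffice. An operator with two orders also has their minimum as an order.

**(R2)** If $\mathcal B=O(\mathsf w)$ and $A(\zeta)\le C\langle d\rangle^{m/2}e^{\lambda|d|^s}A(\zeta')$, then $\|A\mathcal Bf\|\le C\|A\mathsf wf\|$.

**(R3)** Suppose $\mathcal B=O_\circ(p)$ and $A(\zeta)/A(\zeta')\le e^{\lambda|d|^s}(1+C\mathsf e(\zeta)\langle d\rangle^C)$ for $k=k'$, with $\mathsf e$ $\eta$-tempered. Then
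$$|(A\mathcal Bf,Af)|\le\|(C_\circ p+C\mathsf ep)^{1/2}Af\|^2,$$
where $C_\circ$ is independent of $A$.

Multiplication by $f$ is $O(\|f\|_{\lambda,m'})$. By Bernstein's inequality, multiplication by a function of $v$ with derivative bounds as in (2) is $O_\circ(1)$. This covers $J^\circ$, $\alpha^\circ$ and $\mathrm{Ri}$.

**Lemma 2.** *If $\|Y\|_{\lambda,m+1}\le C\epsilon$, then on nonzero modes, uniformly in $t$,*
$$(\Delta^\circ)^{-1}=O_\circ(\ell^{-2}),\qquad\Delta^{-1}-(\Delta^\circ)^{-1}=\epsilon O(\ell^{-2}).$$
*The dependence on $Y$ is Lipschitz.*

*Proof.* We have $J\Delta=-\ell\mathcal A\ell$, where $\mathcal A=\frac k\ell J\frac k\ell+\frac\sigma\ell\alpha\frac\sigma\ell$. The operator $\mathcal A^\circ$ is $O_\circ(1)$ and uniformly positive.

We use the Combes–Thomas argument. Fix $j$ and conjugate $\mathcal A^\circ$ by $\sum_ie^{\delta\min(|i-j|^s,n)}\Box_i$. This changes it in norm by at most
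$$C_\circ\sum_d(e^{\delta|d|^s}-1)e^{-c_\circ|d|^s}.$$
For small $\delta$ the conjugated operator therefore has a bounded inverse, uniformly in $j$ and $n$. Hence $(\mathcal A^\circ)^{-1}=O_\circ(1)$.

A geometric series gives $\|\alpha-\alpha^\circ\|_{\lambda,m}\le C\epsilon$, so $\mathcal A-\mathcal A^\circ=\epsilon O(1)$. For fixed $m'$ the class $O(1)$ is a Banach algebra, and a Neumann series finishes the proof. ∎

The Leray projector $\mathbb P$ equals $\nabla^\perp\Delta^{-1}\operatorname{curl}$ on nonzero modes, and keeps the first component on the zero mode. Put $\mathbb Q=1-\mathbb P$ and $E=e_2\cdot\mathbb P$. By Lemma 2,
$$\mathbb P=O_\circ(1)+\epsilon O(1),\qquad E=O_\circ(p)+\epsilon O(p),\tag{4}$$
where the first terms are $\mathbb P^\circ$ and $E^\circ$. A star denotes the adjoint in $L^2(dx\,dy)=L^2(J\,dz\,dv)$.

## 3. The approximate solution

A *state* is a real quadruple $Z=(Y,H,\Xi,X)$, where $Y,H,\Xi$ depend only on $v$, and $X=(\varpi,\theta)$ has zero $z$-average. At time $t>0$ it represents the flow
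$$\mathbf u=Ve_1+\nabla^\perp\psi,\quad V=v-t\alpha H,\quad\psi=t\Delta^{-1}\partial_z\varpi,\quad\mathbf b=B(y^\circ(v))+\Xi+\theta.$$
Given $Y$, each flow is represented by exactly one state.

If $\partial_tY=H$, then $\partial_t|_yv=-\alpha H$ and $\partial_t|_{x,y}z=-V$. The material derivative is then
$$D=\partial_t+g\cdot\partial,\qquad g=\alpha(-\partial_v\psi,\ \partial_z\psi-H).$$

System (1) is equivalent to the mean equations
$$\partial_t|_yV=\partial_y(\psi_x\psi_y)_0,\qquad \partial_t|_y\mathbf b_0=-\partial_y(\theta\psi_x)_0,$$
together with the nonzero modes of the vorticity and buoyancy equations. Put
$$\mathcal R=J^2\partial_y\mathbf b_0,\qquad\mathsf M(\mathcal R)=\begin{pmatrix}-1&1\\-\mathcal R&0\end{pmatrix}.$$
Substitution turns these equations into
$$\partial_tY=H,\quad\partial_tH+\tfrac2tH=\mathcal N_H,\quad\partial_t\Xi=\mathcal N_\Xi,\quad\partial_tX-\tfrac1t\mathsf M(\mathcal R)X=\mathcal N_X,\tag{5}$$
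where $\mathcal N_X=(\mathcal N_\varpi,\mathcal N_\theta)$ and
$$\begin{aligned}
\mathcal N_H&=\partial_v\big[\alpha H^2-t^{-1}(\psi_x\psi_y)_0\big],&
\mathcal N_\varpi&=t^{-1}V_{yy}\psi-\partial_z^{-1}(g\cdot\partial\,\partial_z\varpi)_{\neq},\\
\mathcal N_\Xi&=\alpha^2\mathcal RH-\partial_y(\theta\psi_x)_0,&
\mathcal N_\theta&=-\alpha^2\mathcal R(\psi_x-t^{-1}J^2\varpi)-(g\cdot\partial\theta)_{\neq}.
\end{aligned}$$

Fix $a'\in(a,\frac12-\mu)$. The eigenvalues of $\mathsf M(\mathrm{Ri}(v))$ are $-\frac12\pm\sqrt{1/4-\mathrm{Ri}(v)}$. Surround all of them by one contour in $\{\operatorname{Re}\le-a'\}$, at positive distance from them. On this contour the resolvent is uniformly Gevrey in $v$, so $e^{\tau\mathsf M(\mathrm{Ri})}=O_\circ(e^{-a'\tau})$ for $\tau\ge0$. Thus
$$|||X|||_\lambda=\sup_{\tau\ge0}e^{a'\tau}\|e^{\tau\mathsf M(\mathrm{Ri})}X\|_{\lambda,m}$$
is equivalent to $\|X\|_{\lambda,m}$, and $e^{\tau\mathsf M(\mathrm{Ri})}$ contracts it by the factor $e^{-a'\tau}$. Define
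$$[Z]_{t,\lambda}=\|Y\|_{\lambda,m+1}+\|\Xi\|_{\lambda,m+1}+t^{1+a}\|H\|_{\lambda,m+1}+t^a|||X|||_\lambda.$$
This norm is nondecreasing in $\lambda$.

Suppose $t\in[T,2T]$ and $[Z]_{t,\lambda}\le2\epsilon$. Then $\|\mathcal R-\mathrm{Ri}\|_{\lambda,m}+\|V_y-\alpha^\circ\|_{\lambda,m'}\le C\epsilon$, and
$$\|(\psi,g)\|_{\lambda,m'}\le C\epsilon T^{-1-a},\qquad\|\psi_x-t^{-1}J^2\varpi\|_{\lambda,m'}\le C\epsilon T^{-2-a}.\tag{6}$$
The first bound follows from Lemma 2 and (3). The second follows from the first, because $\Delta-\alpha^2t^2\partial_z^2=O(T\langle\zeta\rangle^2)$. Each $\partial_y$ costs a factor $T$, except on $z$-averages, where it costs none. Therefore
$$T^{1+a}\|\mathcal N_H\|_{\lambda,0}+\|\mathcal N_\Xi\|_{\lambda,0}+T^a\|\mathcal N_X\|_{\lambda,0}\le C\epsilon T^{-1-a}.\tag{7}$$

**Lemma 3.** *Let $[Z(T)]_{T,\lambda}\le\epsilon$ and $N=T^{2\kappa/s}$. Replace $\mathcal N$ in (5) by $1_{\langle\zeta\rangle\le N}\mathcal N$. The resulting system has a solution $\bar Z$ on $[T,2T]$ with $\bar Z(T)=Z(T)$ and*
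$$[\bar Z(t)]_{t,\lambda}\le(1+CT^{-a/2})\epsilon.$$
*The flow $(\bar{\mathbf u},\bar{\mathbf b})$ that it represents solves (1) with forces $F=(F^u,F^b)$ added on the right, where $\operatorname{div}F^u=0$ and*
$$\|F\|_{\lambda-T^{-\kappa},m}\le C_n\epsilon T^{-n}\quad\text{for every }n.\tag{8}$$

*Proof.* The truncated system is a locally Lipschitz ODE in the Banach space of states. The truncation recovers $m+1$ derivatives at the cost $N^{m+1}\le T^{a/2}$. So, while $[\bar Z]\le2\epsilon$, the terms in (7) contribute at most $C\epsilon T^{-a/2}$ after integration in time.

The linear term in the $H$ equation decreases $t^{1+a}\|H\|$, and $Y$ changes by at most $C\epsilon T^{-a}$. For $X$, use Duhamel's formula with $\mathsf M(\mathrm{Ri})$ and then Gronwall's inequality. The term containing $\mathcal R-\mathrm{Ri}$ is absorbed because $C\epsilon\le a'-a$. This proves the bound on $\bar Z$.

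With $\mathcal N'=1_{\langle\zeta\rangle>N}\mathcal N$, the forces are
$$F^u=t\alpha\mathcal N'_He_1-t\nabla^\perp\Delta^{-1}\partial_z\mathcal N'_\varpi,\qquad F^b=-\mathcal N'_\Xi-\mathcal N'_\theta.$$
Since $T^{-\kappa}N^s=T^\kappa$, (8) follows from (7). ∎

## 4. The Jacobi equation

In Sections 4–6, the coordinates and the quantities $D,g,V,\psi,\theta,P$ are those of the approximate solution. For a parameter $R\ge T^7$ put
$$\varphi=\min(\langle\zeta\rangle,R)^s,\qquad\lambda_t=\lambda-T^{-1-\kappa}t,\qquad|f|_n=\|e^{\lambda_t\varphi}\langle\zeta\rangle^nf\|.$$
The cutoff $R$ makes these norms finite on $H^\infty$. No constant depends on $R$. The notation $O(\cdot)$ now refers to the radius $\lambda_t$.

The main estimate is the following.

**Proposition 4.** *Let $(w,h)$ be a real $H^\infty$ solution on $[T,t_1]\subset[T,2T]$ of*
$$Dw+w\cdot\nabla\bar{\mathbf u}+\nabla\pi=he_2+f^u,\qquad Dh+w\cdot\nabla\bar{\mathbf b}=f^b,\qquad\operatorname{div}w=0,$$
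*that vanishes at time $T$. Then $|(w,h)(t)|_0\le T^K\sup_{[T,t]}|f|_0$.*

We shall use the rates
$$q=\sup_{l\in\mathbb Z\setminus\{0\}}\langle t-\eta/l\rangle^{-1},\qquad r_1=T^{-1-2\kappa}\varphi,\qquad r=\max(q,r_1).$$
We have $p\le q$ and $1/(3T)\le q\le1$. The function $1/q$ is 1-Lipschitz in $t$ and in $\eta$. Hence $q$ and $r$ are tempered, and $|\partial_tr|\le r^2$. The choice of $\kappa$ gives
$$T^{-1-a}\min(\langle\zeta\rangle,T^2)\le T^{1-a-2s}\varphi\le r_1.\tag{9}$$
This is where $s>1-a/2$ is used. It also follows that $T^{-1-a}\varphi\le r_1$, and that $r=r_1\ge1$ for $|\zeta|\ge T^2$.

Define the displacement $\xi$ by
$$D\xi=\xi\cdot\nabla\bar{\mathbf u}+w,\qquad\xi(T)=0.$$
It is divergence free. Put
$$\Pi=\mathbb PD\xi,\qquad\rho=h+\xi\cdot\nabla\bar{\mathbf b},\qquad\mathbf X=(\xi,\Pi,\rho),\qquad\mathsf r=\operatorname{diag}(r,1,1).$$

**Lemma 5.** *We have*
$$D\mathbf X=\mathcal L\mathbf X+\mathcal K\mathbf X+(0,\mathbb Pf^u,f^b),\qquad\mathsf r\mathcal K\mathsf r^{-1}=\epsilon O(r).\tag{10}$$
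*Here $\mathcal L$ depends only on the steady state. With $S^\circ\xi=\mathbb Q^\circ(U'\xi^ye_1)$, it is*
$$\mathcal L\mathbf X=\big(\Pi+S^\circ\xi,\ \ S^\circ\Pi+\mathbb P^\circ S^{\circ*}S^\circ\xi-E^{\circ*}B'E^\circ\xi+E^{\circ*}\rho,\ \ 0\big),$$
*and $S^\circ=O_\circ(p)$.*

*Proof.* **The equations.** For any function $\phi$ we have $D(\xi\cdot\nabla\phi)=w\cdot\nabla\phi+\xi\cdot\nabla D\phi$. Applying this to $\bar{\mathbf b}$ and $\bar{\mathbf u}$ gives
$$D\rho=f^b+\xi\cdot\nabla F^b,\qquad D^2\xi=-\nabla\pi-(\nabla^2P)\xi+\rho e_2+f^u+\xi\cdot\nabla F^u.\tag{11}$$

Let $\tilde u=\nabla^\perp\psi$ and $S=S_0+S_1$, where, for a vector field $\mathbf a$,
$$S_0\mathbf a=\mathbb Q(V_y\mathbf a^ye_1)=\nabla\Delta^{-1}\partial_x(V_y\mathbf a^y),\qquad S_1\mathbf a=\mathbb Q(\mathbb P\mathbf a\cdot\nabla\tilde u).$$
If $\mathbf a$ is divergence free, so is $D\mathbf a-\mathbf a\cdot\nabla\bar{\mathbf u}$. Hence $\mathbb QD\mathbf a=S\mathbf a$. If $\mathbf a$ is a gradient, so is $D\mathbf a+\sum_j\mathbf a^j\nabla\bar{\mathbf u}^j$. Hence $\mathbb PD\mathbf a=-\mathbb PS^*\mathbf a$. Therefore
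$$D\xi=\Pi+S\xi,\qquad D\Pi=S\Pi+\mathbb PS^*S\xi+\mathbb PD^2\xi.\tag{12}$$
We now estimate the operators in (11) and (12).

**The operator $S$.** Lemma 2 gives $S^\circ=O_\circ(p)$ and $S_0-S^\circ=\epsilon O(p)$. By (6), $S_1=\epsilon O(T^{1-a})$.

The Lie bracket of divergence-free fields is divergence free, so also $S_1=\mathbb Q(\tilde u\cdot\nabla)\mathbb P$. Since $\tilde u\cdot\nabla=\alpha(\psi_z\partial_v-\psi_v\partial_z)$, this gives $S_1=\epsilon O(T^{-1-a}\langle\zeta\rangle)$. Taking the minimum and using (9), we obtain $S_1=\epsilon O(r)$.

**The pressure.** We have
$$\Delta P=\partial_y\bar{\mathbf b}-2V_y\psi_{xx}-2(\psi_{xy}^2-\psi_{xx}\psi_{yy}).$$
By (3), (6) and Lemma 2,
$$\|\partial_y^2P_0-B'\circ y^\circ\|_{\lambda,m'}\le C\epsilon,\qquad\|P_{\neq}\|_{\lambda,m'}\le C\epsilon T^{-1-a}.$$
Hence $\mathbb P(\nabla^2P_0)\mathbb P=E^{\circ*}B'E^\circ+\epsilon O(q^2)$.

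For $P_{\neq}$, put $\mathcal C\mathbf a=(\mathbb P\mathbf a\cdot\nabla z,\ \mathbb P\mathbf a\cdot\nabla v)$. The chain rule gives
$$\mathbb P(\nabla^2P_{\neq})\mathbb P=\mathcal C^*(\partial^2P_{\neq})\mathcal C+E^*(\alpha_v\,\partial_yP_{\neq})E.$$
The last term is $\epsilon O(q^2)$.

On nonzero modes, write $\mathbb P\mathbf a=\nabla^\perp\phi$. Then $\mathcal C\mathbf a=\alpha(-\phi_v,\phi_z)$. So $\mathcal C$ commutes with $\partial_z$ and is $O(\gamma)$, where $\gamma=\langle\zeta\rangle/\ell$ for $k\neq0$ and $\gamma=1$ for $k=0$. We claim that
$$\gamma(\zeta)\gamma(\zeta')\le C\langle d\rangle^3q(\zeta)\min(\langle\zeta\rangle,T^2)\qquad\text{if }k\ne k'.\tag{13}$$

For $k\ne0$, (3) gives $\gamma\le Cq\min(\langle\zeta\rangle,T)$. This settles the case $kk'=0$. If $kk'\ne0$, then
$$t\le|k-k'|t\le\ell(\zeta)+\ell(\zeta')+|d|.$$
So one of the two frequencies has $\ell\ge T/(C\langle d\rangle)$, and there $\gamma\le C\langle d\rangle\min(\langle\zeta\rangle/T,T)$. At the other frequency, $\gamma\le CTq$. This proves (13).

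Multiplication by $\partial^2P_{\neq}$ only couples different values of $k$. By (13) and (9),
$$\mathcal C^*(\partial^2P_{\neq})\mathcal C=\epsilon O(qr_1).$$

Finally, multiplication by $\nabla F$ is $\epsilon O(T^{-2})$ by (8), and hence $\epsilon O(r^2)$. Together with (4), these bounds give (10). ∎

## 5. Limiting absorption for the steady state

The operator $\mathcal L$ is not small, so we need a spectral estimate for it. Fix $k\ge1$, and let $\mathcal L$ act on functions $e^{ikx}\mathbf Y(v)$. In these variables $\mathcal L$ is independent of time, and the frequency dual to $v$ is $\sigma$. We use a Sobolev space of variable order, in the spirit of [8]:
$$\mathfrak n(\sigma)=e^{M\operatorname{arsinh}\sigma},\qquad\mathsf p=\operatorname{diag}(p,1,1),\qquad\|\mathbf Y\|_{\mathcal H}=\|\mathfrak n\,\mathsf p\mathbf Y\|.$$
Note that $\mathsf p\mathcal L\mathsf p^{-1}=O_\circ(p)$, uniformly in $k$.

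Call a distribution $\phi(v)$ *outgoing* if $\langle\sigma\rangle^{-3}\mathfrak n\hat\phi\in L^2$. Since $M\ge4$, this implies $\langle\sigma\rangle\hat\phi\in L^2(0,\infty)$.

**Lemma 6.** *Let $\operatorname{Im}c\ge0$ and $W=U-c=v-c$. The equation*
$$\partial_y(W^2\partial_y\phi)-k^2W^2\phi+B'\phi=0\tag{14}$$
*has no nonzero outgoing solution.*

*Proof.* **Case (C).** The function $\Phi=e^{ic\sigma}\hat\phi$ solves $((\sigma^2+k^2)\Phi')'+\beta^2\Phi=0$, and $\sigma\Phi\in L^2(0,\infty)$. Both exponents at infinity, $-\frac12\pm\sqrt{1/4-\beta^2}$, have real part greater than $-1$. Hence $\Phi=0$.

**Case (MH).** For large $|y|$ the equation reads $(W\phi)_{yy}=(k^2+o(1))W\phi$. At each end, the tempered solutions therefore form a one-dimensional space and decay exponentially.

If $\operatorname{Im}c>0$, we use Howard's substitution $\Psi=W^{1/2}\phi$ [11]. The left side of (14) equals
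$$W^{1/2}\Big[(W\Psi_y)_y-\big(k^2W+\tfrac12U''\big)\Psi+\big(B'-\tfrac14U'^2\big)\Psi/W\Big].\tag{15}$$
Multiply by $W^{-1/2}\bar\Psi$, integrate, and take imaginary parts. This gives
$$\int|\Psi_y|^2+k^2|\Psi|^2+(B'-\tfrac14U'^2)|\Psi/W|^2\,dy=0,$$
so $\phi=0$.

If $c$ is real, we use the critical-layer argument of [14, 5]. Let $\nu=\sqrt{\mathrm{Ri}-1/4}>0$ at $v=c$, and let $\varkappa=\frac12+i\nu$. In the variable $\log|W|$, equation (14) has constant coefficients up to an integrable error as $W\to0$. So on $\pm W>0$,
$$\phi=\mathsf a_\pm|W|^{\varkappa-1}+\mathsf b_\pm|W|^{\bar\varkappa-1}+\text{(bounded)},$$
and $(\mathsf a_\pm,\mathsf b_\pm)$ determine $\phi$ on that side. The decaying solution on each side is a multiple of a real solution. Hence $|\mathsf a_\pm|=|\mathsf b_\pm|$.

The distribution $\phi$ may also have a part supported at $v=c$. Thus, modulo $L^2(1,\infty)$, the function $e^{ic\sigma}\hat\phi$ is a polynomial plus
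$$\Gamma(\varkappa)\big(\mathsf a_+e^{-i\pi\varkappa/2}+\mathsf a_-e^{i\pi\varkappa/2}\big)\sigma^{-\varkappa}+\Gamma(\bar\varkappa)\big(\mathsf b_+e^{-i\pi\bar\varkappa/2}+\mathsf b_-e^{i\pi\bar\varkappa/2}\big)\sigma^{-\bar\varkappa}.$$
Since $\phi$ is outgoing, the polynomial and both brackets vanish. So $|\mathsf a_-|=e^{\pi\nu}|\mathsf a_+|$ and $|\mathsf b_-|=e^{-\pi\nu}|\mathsf b_+|$. All four coefficients are therefore zero, and $\phi=0$. ∎

**Lemma 7.** *If $\mathbf Y\in C([T,t_1];\mathcal H)$ solves $(\partial_t+ikv-\mathcal L)\mathbf Y=\mathbf f$ with $\mathbf Y(T)=0$, then*
$$\int_T^{t_1}\|p^{1/2}\mathbf Y\|_{\mathcal H}^2\,dt\le C_k\int_T^{t_1}\|p^{-1/2}\mathbf f\|_{\mathcal H}^2\,dt.$$

*Proof.* In Fourier variables $ikv=-k\partial_\sigma$, and $\mathcal L$ is bounded on $\mathcal H$. So $\mathcal L-ikv$ generates a group. Put $p_c=p+k\operatorname{Im}c$. We claim that on the domain of the generator, uniformly for $\operatorname{Im}c>0$,
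$$\|p_c^{1/2}\mathbf Y\|_{\mathcal H}\le C_k\|p_c^{-1/2}\mathbf f\|_{\mathcal H},\qquad\text{where }\mathbf f=(ikW-\mathcal L)\mathbf Y.\tag{16}$$
This bounds the resolvent by $C_k/\operatorname{Im}c$. By connectedness the whole half-plane then lies in the resolvent set. The lemma follows from (16) and the Paley–Wiener theorem, after extending the forcing by zero.

To prove (16), integrate by parts in $\sigma$ to get
$$\operatorname{Re}(ikv\mathbf Y,\mathbf Y)_{\mathcal H}\ge(M-1)\|p^{1/2}\mathbf Y\|^2_{\mathcal H}.$$
Apply (R3) with $A=\mathfrak n$ and $\mathsf e=\langle\sigma\rangle^{-1}$. If $M\ge C_\circ+3$, a condition independent of $k$, we obtain
$$\|p_c^{1/2}\mathbf Y\|_{\mathcal H}\le C\|p_c^{-1/2}\mathbf f\|_{\mathcal H}+C\|1_{|\sigma|\le C}\mathbf Y\|.\tag{17}$$

Suppose (16) fails. Take $c_n$ and $\mathbf Y_n$ for which its left side equals $1$ and $\|p_{c_n}^{-1/2}\mathbf f_n\|_{\mathcal H}\to0$. By (17), $\|1_{|\sigma|\le C}\mathbf Y_n\|$ is bounded below. Hence $\operatorname{Im}c_n$ is bounded.

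Translate in $v$ so that $\operatorname{Re}c_n=0$. Along a subsequence $c_n\to c$, and the translated coefficients converge in $C^\infty_{\rm loc}$ to those of a steady state satisfying the same hypotheses. The corresponding operators $\mathcal L$ and their adjoints converge strongly on every Sobolev space. This is clear for the coefficients, and for the inverse Laplacians it follows from
$$\Delta_n^{-1}-\Delta_\infty^{-1}=\Delta_n^{-1}(\Delta_\infty-\Delta_n)\Delta_\infty^{-1}.$$
The equation bounds $\hat{\mathbf Y}_n$ in $H^1_{\rm loc}(d\sigma)$. So a subsequence has a **nonzero** weak limit $\mathbf Y=(\xi,\Pi,\rho)$, with $p^{1/2}\mathbf Y\in\mathcal H$ and $ikW\mathbf Y=\mathcal L\mathbf Y$ for the limiting steady state. Its components and their first derivatives are outgoing.

An outgoing distribution annihilated by $W$ vanishes. The third equation therefore gives $\rho=0$. Taking divergences of the other two gives
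$$W\operatorname{div}\Pi=0,\qquad ikW\operatorname{div}\xi=\operatorname{div}\Pi.$$
So $\Pi$ and $\xi$ are divergence free. Reversing the derivation of (12) gives $\operatorname{curl}(-k^2W^2\xi+B'\xi^ye_2)=0$. This is (14) for $\phi=\xi^y$. By Lemma 6, $\xi^y=0$. Then $\xi=0$ and $\Pi=0$, a contradiction. ∎

## 6. Proof of Proposition 4

### Step 1: the weight

Let $\chi(\zeta)=\min\big(1,(2-|\zeta|/T^2)_+\big)$, and define
$$G(\tau)=\cos\tau\,\operatorname{arsinh}(T\sin\tau),\qquad\mathfrak m=e^{M\chi G(\pi|\eta|/t)},\qquad A=e^{\lambda_t\varphi-Mt/T}\,\mathfrak m.$$
The function $G$ is $\pi$-periodic, with
$$|G|\le\log3T,\qquad\Big|G'(\tau)-\frac T{\langle T\sin\tau\rangle}\Big|\le1+\log3T.$$
Put $\delta=\operatorname{dist}(\eta,t\mathbb Z)$. Then $\delta\le T|\sin(\pi\eta/t)|\le\pi\delta$.

We use the inequalities
$$|\operatorname{arsinh}\tau-\operatorname{arsinh}\tau'|\le2\log(1+|\tau-\tau'|),\qquad \min(1,|d|/T)\log3T\le C_\circ\log(2+|d|).$$
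With the bounds on $G$, they give
$$\mathfrak m^{\pm1}\le(3T)^M,\qquad\frac{\mathfrak m(\zeta)}{\mathfrak m(\zeta')}\le C\langle d\rangle^{C_\circ M},\qquad|\partial_\eta\log\mathfrak m|\le C\langle\delta\rangle^{-1/2}.\tag{18}$$
Since $m\gg M$, rule (R2) applies to $A$ times any of the powers of $r$ used below. Rule (R3) applies with $\mathsf e=\langle\delta\rangle^{-1/2}$.

Let $q_1=|\eta|/(T\langle\delta\rangle)$. Treating the cases $|\eta|\le|l|t/2$ and $|\eta|>|l|t/2$ separately in the definition of $q$, we find $q\le2q_1+2/T$. By (9), $\chi|\eta|T^{-2}\log T\le Cr_1$. Hence, for $T_0$ large,
$$\Lambda:=-\partial_t\log A\ \ge\ \tfrac12T^\kappa r_1+\tfrac M4\chi q_1+\tfrac MT\ \ge\ \tfrac M8r.\tag{19}$$

### Step 2: transport

For any multiplier $\mathsf w$ and any function $\phi$,
$$\operatorname{Re}(\mathsf w(g\cdot\partial\phi),\mathsf w\phi)=-\tfrac12\int(\partial\cdot g)|\mathsf w\phi|^2+\operatorname{Re}([\mathsf w,g\cdot\partial]\phi,\mathsf w\phi).\tag{20}$$
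The commutator has Fourier kernel bounded by $C|\hat g(d)|\,|\zeta'|\,|\mathsf w(\zeta)-\mathsf w(\zeta')|$. If $\mathsf w$ is $e^{\lambda_t\varphi}\langle\zeta\rangle^n$ or $e^{\lambda_t\varphi}\varphi$, the mean value theorem gives
$$|\zeta'|\,|\mathsf w(\zeta)-\mathsf w(\zeta')|\le C|d|e^{\lambda_t\varphi(d)}\varphi(\zeta')\mathsf w(\zeta')\qquad\text{for }|\zeta'|\ge2|d|.\tag{21}$$

Now let $\mathsf w=A$ or $\mathsf w=Ar$. If $|\zeta'|\ge\max(4T^2,2|d|)$, then $\mathfrak m=1$ and $r=r_1$ at both frequencies, so (21) applies. Otherwise $|\zeta'|\le C\langle d\rangle\min(\langle\zeta'\rangle,T^2)$, and we use (18) directly. In both cases (6) and (9) give
$$|\operatorname{Re}(\mathsf w(g\cdot\partial\phi),\mathsf w\phi)|\le C\epsilon\|r^{1/2}\mathsf w\phi\|^2.\tag{22}$$

### Step 3: the energy inequality

Put
$$\mathbf X^\sharp=A\mathsf r\mathbf X,\qquad\mathcal E=\|\mathbf X^\sharp\|^2,\qquad\mathcal D=\|r^{1/2}\mathbf X^\sharp\|^2.$$
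Write $\mathcal L\mathbf X=(\Pi,0,0)+\mathcal L'\mathbf X$, so that $\mathsf r\mathcal L'\mathsf r^{-1}=O_\circ(p)$.

Differentiate $\frac12\mathcal E$ using (10). The term $(\Pi,0,0)$ and the derivative of $\mathsf r$ each contribute at most $\mathcal D$. Transport and $\mathcal K$ contribute at most $C\epsilon\mathcal D$, by (22) and (R2). The forcing contributes at most $\mathcal D+T^K|f|_0^2$. We treat $\mathcal L'$ by (R3). Taking $M\ge16(C_\circ+5)$ and using (19), we get
$$\tfrac12\dot{\mathcal E}+\mathcal D+\tfrac12\|\Lambda^{1/2}\mathbf X^\sharp\|^2\le C\|p^{1/2}\langle\delta\rangle^{-1/4}\mathbf X^\sharp\|^2+T^K|f|_0^2.$$

By (19), we have $Cp\langle\delta\rangle^{-1/2}\le\Lambda/2$ in each of three cases:

- $|\zeta|\ge T^2$;
- $\delta\ge C_1$, for a large constant $C_1$;
- $|\zeta|\le T^2$, $\delta\le C_1$ and $|\eta|\ge C_2T$, for a larger constant $C_2$.

In the remaining case, $|\eta-lt|\le C_1$ for some integer $|l|\le C_2+1$. Then $p\le C/T$, unless $k=l\ne0$. So there is a constant $L_1$, independent of $L$ and $T$, such that
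$$\dot{\mathcal E}+\mathcal D\le\frac CT\mathcal E+C\|1_{\{k\ne0,\ \ell\le L_1\}}\mathbf X^\sharp\|^2+T^K|f|_0^2.\tag{23}$$

### Step 4: the remaining frequencies

Since the solution is real, it suffices to treat $1\le k\le L_1$. Take $L\ge\langle L_1\rangle^2$ and put
$$\vartheta(\sigma)=\Big(1-\frac{\log\langle\sigma\rangle}{\log L}\Big)_+,\qquad\Theta=\vartheta(\eta-kt)\,e^{\lambda_t\varphi}.$$
On the strip $|\sigma|\le L$, for $T_0$ large depending on $L$,
$$r=p,\qquad C^{-1}\mathfrak n\le\mathfrak m\le C\mathfrak n,\qquad T/2\le|\zeta|\le CT.\tag{24}$$
Indeed, there $r_1\le CT^{s-1}$ and $G(\pi\eta/t)=\operatorname{arsinh}(\pi\sigma T/t)+o(1)$ as $T\to\infty$.

Write the $k$-th mode of $\Theta\mathbf X$ as $e^{ikx}\mathbf Y(t,v)$. It satisfies the equation of Lemma 7, with $\mathbf f$ the $k$-th mode of
$$(\partial_t\Theta)\mathbf X+[\Theta,\mathcal L']\mathbf X+\Theta(\mathcal K-g\cdot\partial)\mathbf X+\Theta(0,\mathbb Pf^u,f^b).$$
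We bound these four terms in the norm $\|p^{-1/2}\cdot\|_{\mathcal H}$.

*First term.* The function $\partial_t\Theta$ is supported in the strip, where $|\partial_t\Theta|\le Ce^{\lambda_t\varphi}(p/\log L+T^{s-1})$. For $T_0$ large, this term contributes at most $C\mathcal D^{1/2}/\log L$.

*Second term.* The block $\Box_i[\Theta,\mathcal L']\Box_j$ vanishes unless one of the two boxes meets the strip. We may subtract a constant from $\Theta$, so the block gains the oscillation of $\Theta$ over the two boxes. That oscillation is at most
$$C\Big(\frac1{\log L}+T^{s-1}\Big)\langle i-j\rangle\,e^{\lambda_t|i-j|^s}e^{\lambda_t\varphi(j)}.$$
Comparing weights through the box that meets the strip gives $\mathfrak n(i)\le C\langle i-j\rangle^C\mathfrak m(j)$. Since $\mathsf p\mathcal L'\mathsf p^{-1}=O_\circ(p)$ and $p\le r$, Schur's test again gives $C\mathcal D^{1/2}/\log L$.

*Third and fourth terms.* By (6) and (9), $1_{|\zeta|\le T^2}\,g\cdot\partial=\epsilon O(r)$. By (10), (24) and (R2), these terms contribute at most $C\epsilon\mathcal D^{1/2}+T^K|f|_0$.

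Since $\vartheta\ge1/2$ for $|\sigma|\le L_1$, Lemma 7 now gives
$$\int_T^t\|1_{\{k\ne0,\ \ell\le L_1\}}\mathbf X^\sharp\|^2\le C\Big(\epsilon+\frac1{\log L}\Big)^2\int_T^t\mathcal D+T^K\sup|f|_0^2.$$
Choose $L$ large and $\epsilon$ small, and insert this in the time integral of (23). Gronwall's inequality yields $\mathcal E\le T^K\sup|f|_0^2$.

Finally, $w=\Pi-\mathbb P(\xi\cdot\nabla\bar{\mathbf u})$ and $h=\rho-\xi\cdot\nabla\bar{\mathbf b}$. By (18) and $r\ge1/(3T)$, we have $|(w,h)|_0^2\le T^K\mathcal E$. This proves Proposition 4. ∎

## 7. Global existence

**Proposition 8.** *Suppose that at time $T$ a solution of (1) is represented by a state with $[Z(T)]_{T,\lambda}\le\epsilon$. Then it extends to $[T,2T]$. The state $Z(t)$ that represents it with $Y=\bar Y$ satisfies*
$$[Z(t)-\bar Z(t)]_{t,\lambda-3T^{-\kappa}}\le C_n\epsilon T^{-n}\qquad\text{for every }n.$$

*Proof.* Let $(w,h)=(\mathbf u-\bar{\mathbf u},\mathbf b-\bar{\mathbf b})$. It vanishes at time $T$ and solves the system of Proposition 4 with $f=-w\cdot\nabla(w,h)-F$. This forcing loses a derivative, which we recover by a crude Eulerian estimate.

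Put $\varsigma=\operatorname{curl}w$ and $\tilde g=g+(w\cdot\nabla z,\ w\cdot\nabla v)$. Then
$$\begin{aligned}(\partial_t+\tilde g\cdot\partial)\varsigma&=h_x-w\cdot\nabla\operatorname{curl}\bar{\mathbf u}-\operatorname{curl}F^u,\\(\partial_t+\tilde g\cdot\partial)h&=-w\cdot\nabla\bar{\mathbf b}-F^b.\end{aligned}$$
Let
$$\mathcal F^2=|\varsigma|_3^2+|h|_4^2,\qquad\mathcal G^2=|\varphi^{1/2}\varsigma|_3^2+|\varphi^{1/2}h|_4^2.$$
By Lemma 2, (3) and $\partial_vw_0^x=-J\varsigma_0$, we have $|w|_4\le CT\mathcal F+C\|w\|$.

Apply (20) to $\tilde g$, with $\mathsf w=e^{\lambda_t\varphi}\langle\zeta\rangle^n$ and $n=3,4$. Use (21) when $|\zeta'|\ge2|d|$. Otherwise use $\mathsf w(\zeta)+\mathsf w(\zeta')\le C\mathsf w(d)e^{\lambda_t\varphi(\zeta')}$. By Young's inequality, the transport terms are at most $C|\tilde g|_4\mathcal G^2$.

While $\mathcal F+\|w\|\le T^{-4}$, we have $|\tilde g|_4\le CT^{-1-a}$. The decrease of $\lambda_t$ then absorbs the transport terms, and
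$$\frac d{dt}\mathcal F^2+T^{-1-\kappa}\mathcal G^2\le CT^3\big(\mathcal F^2+\|w\|^2+|F|_4^2\big).\tag{25}$$
For $\langle\zeta\rangle\ge T^7$ we have $T^{-1-\kappa}\varphi\ge T^4$, so the left side absorbs that part of $CT^3\mathcal F^2$. The remaining part is at most $T^K|(w,h)|_0^2$. Hence
$$\mathcal F(t)\le T^K\sup_{[T,t]}\big(|(w,h)|_0+|F|_4\big).$$

Let $\mathcal S(t)=\sup_{[T,t]}(\mathcal F+|(w,h)|_0)$. Since $|f|_0\le CT^3\mathcal S^2+|F|_0$, Proposition 4 gives
$$\mathcal S\le T^K\big(\mathcal S^2+\sup|F|_4\big).$$
By (8) and continuity, $\mathcal S\le2T^K\sup|F|_4\le C_n\epsilon T^{-n}$ as long as the solution exists in $[T,2T]$. Its $H^3$ norm therefore stays bounded, and it exists on the whole interval.

Now let $R\to\infty$. We have
$$Z-\bar Z=\big(0,\ -Jw_0^x/t,\ h_0,\ (t^{-1}\partial_z^{-1}\varsigma_{\neq},h_{\neq})\big).$$
Since $\lambda_t\ge\lambda-2T^{-\kappa}$, giving up a further $T^{-\kappa}$ of radius recovers $m+1$ derivatives at the cost of a power of $T$. ∎

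**Proof of Theorem 1 (i) and (ii).** For $\lambda_0$ small, the data satisfy $\|(u,b)(0)\|_{\lambda_0,4}\le C\varepsilon$ in the variables $(x,U(y))$.

On $[0,T_0]$, take the steady state itself as the approximate solution, with $Y=0$ and $F=0$. The derivation of (25) applies with $T=T_0$ and $\lambda=\lambda_0$. The basic energy estimate gives $\|(u,b)\|\le Ce^{Ct}\varepsilon$. By Gronwall's inequality, for $\varepsilon$ small the solution reaches time $T_0$ with $|(u,b)|_4\le C(T_0)\varepsilon$, uniformly in $R$. The state with $Y=0$ then satisfies
$$[Z(T_0)]_{T_0,\lambda_0-2T_0^{-\kappa}}\le C(T_0)\varepsilon.$$

Apply Lemma 3 and Proposition 8 successively with $T=2^jT_0$. Each step multiplies the bound by $1+CT^{-a/2}$ and reduces the radius by $3T^{-\kappa}$. For $T_0$ large, the product of these factors is at most $2$, and the radius stays above $\lambda_*=\lambda_0/2$. So the solution is global, and
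$$[Z(t)]_{t,\lambda_*}\le2C(T_0)\varepsilon\qquad(t\ge T_0).$$
From now on, constants may depend on $T_0$. Part (i) follows from (6).

For (ii), integrate
$$\partial_tu_0^x=-\partial_y(u^x_{\neq}u^y)_0,\qquad\partial_tb_0=-\partial_y(b_{\neq}u^y)_0.$$
On averages $\partial_y=\alpha\partial_v$, so by (i) the right sides are at most $C_n\varepsilon^2\langle t\rangle^{-1-2a}$ in $H^n$. ∎

## 8. Sharp rates and overturning

Assume (MH), so that $a>1/4$. In this section $O(\cdot)$ has its usual meaning.

**Proof of (iii).** Let $X=(\varpi,\theta)$ belong to the piecewise defined approximate solution. Its jumps at dyadic times, and its distance from the exact solution, are $O(\varepsilon t^{-n})$ for every $n$.

By (5) and (7), $\mathcal R$ converges in every $C^n$ to a limit $\mathcal R_\infty(v)$, at the rate $\varepsilon t^{-a}$. For $\varepsilon$ small, $\inf\mathcal R_\infty>1/4$. With $\mathsf M_\infty=\mathsf M(\mathcal R_\infty)$, the matrices $t^{1/2}t^{\mathsf M_\infty}$ and their inverses are uniformly bounded. Between jumps,
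$$\partial_t(t^{-\mathsf M_\infty}X)=O(\varepsilon t^{-1/2-2a}),$$
which is integrable. So there is a profile $X_\infty(z,v)$, of size $O(\varepsilon)$ and with zero $z$-average, such that
$$X=t^{\mathsf M_\infty(v)}X_\infty+O(\varepsilon t^{-2a})\qquad\text{in }L^2\cap L^\infty.\tag{26}$$
The same holds after applying $\partial_z$.

By (6), up to errors $O(\varepsilon t^{-1-a})$,
$$u^x_{\neq}=J\varpi,\qquad tu^y=J^2\varpi,\qquad b_{\neq}=\theta.$$
This proves (iii). ∎

**Proof of (iv).** Up to errors $O(\varepsilon)$, we have $\operatorname{curl}u=t\partial_z\varpi$ and $\nabla b=-\alpha t\,\partial_z\theta\,e_2$.

If $X_\infty\ne0$, then $\partial_zX_\infty\ne0$, and (26) gives the growth rate. At a point where $\partial_zX_\infty\neq0$, the vector $t^{1/2}t^{\mathsf M_\infty}\partial_zX_\infty$ travels around an ellipse centred at the origin, periodically in $\log t$. This gives the statement about $\partial_y\mathbf b$.

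It remains to show that $X_\infty=0$ forces the solution to be a shear flow.

*Rapid decay.* Regard $g,J,V,\mathcal R$ as coefficients. Then $\mathcal N_X$ is linear in $X$, and the proof of (7) gives, for a fixed $n_0$,
$$\|(\partial_t-\mathsf M_\infty/t)X\|\le Ct^{-1-a}\|X\|_{H^{n_0}}.$$
Suppose that $X_\infty=0$ and that $X=O(t^{-j})$ in every Sobolev norm, for some $j\ge a$. Integration from infinity gives $\|X\|=O(t^{-j-a})$. Interpolation then gives $X=O(t^{-j-a/2})$ in every Sobolev norm.

So $X$ decays faster than any power of $t$. By the equations for the averages, so does
$$\mathbf d=(u-u_\infty e_1,\ b-b_\infty),$$
in every $H^n(dx\,dy)$.

*A polynomial bound for the linear flow.* Let $\mathcal L_\infty$ be the Eulerian linearization of (1) at the limiting shear flow, acting on $L^2$. This flow satisfies (MH), and we denote it again by $(U,B)$. We claim that
$$\|e^{t\mathcal L_\infty}\|\le C\langle t\rangle^{3/2}\qquad(t\in\mathbb R).\tag{27}$$

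The zero mode is stationary. For $k\ge1$ and $\delta=k|\operatorname{Im}c|>0$, suppose $(-ikc-\mathcal L_\infty)(w,h)=f$. Write $w=\nabla^\perp(W\phi)$, with $W=U-c$. Then $h=-B'\phi+f^b/(ikW)$, and $\phi$ solves (14) with right side $(ik)^{-1}(\operatorname{curl}f^u+f^b/W)$.

Use (15) as before, and integrate the curl by parts. With $\Psi=W^{1/2}\phi$, this gives
$$\|(\Psi_y,k\Psi,\Psi/W)\|\le Ck^{-1}|\operatorname{Im}c|^{-3/2}\|f\|.$$
Hence, on a region $k|W|\le C_1$, the norm of $(w,h)$ is at most $C(\delta^{-3/2}+\delta^{-1})\|f\|$. The equation itself gives $\|kW(w,h)\|\le C\|(w,h)\|+\|f\|$, which controls the complementary region when $C_1$ is large. So the resolvent is bounded by $C\max(1,\delta^{-3/2})$ at distance $\delta$ from the imaginary axis.

Compare with a distant vertical line by the resolvent identity, and apply the Paley–Wiener theorem. For $\delta\le1$ this gives
$$\int_0^\infty e^{-2\delta t}\|e^{\pm t\mathcal L_\infty}f\|^2dt\le C\delta^{-3}\|f\|^2.$$
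The group is bounded on unit time intervals, so taking $\delta=1/\langle t\rangle$ proves (27).

*Conclusion.* By Duhamel's formula from $t=+\infty$,
$$\|\mathbf d(t)\|\le C\int_t^\infty\tau^{3/2}\|\nabla\mathbf d(\tau)\|_{L^\infty}\|\mathbf d(\tau)\|\,d\tau.$$
For large $t$, the right side is at most $\frac12\sup_{\tau\ge t}\|\mathbf d(\tau)\|$. So $\mathbf d$ vanishes for large $t$, and by uniqueness for all $t$. The data are then independent of $x$. ∎
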